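\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\underline{d}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Quot}{Quot}

\theoremstyle{plain}
\newtheorem{IntroThm}{Theorem}
\newtheorem{IntroCor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Fr\"oberg's problem for projective varieties]{Matrices of forms and Fr\"oberg's problem for projective varieties}
\author{Claude}
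\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hilbert function of an ideal generated by general forms on an arbitrary projective variety of dimension $n$. In characteristic zero we show that, up to an error of lower order, it depends on the variety only through its dimension and degree. The same method proves Nicklasson's conjecture on powers of general forms to leading order. For more than $2^n$ forms of the same large degree we determine the Hilbert function exactly, on every variety and in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

The base field $\K$ is algebraically closed, and varieties are reduced and irreducible.

The subject of this article is the following problem: given a projective variety $X$ with homogeneous coordinate ring $R$, determine the Hilbert function of $R/(f_1,\ldots,f_r)$ for general forms $f_i$ of prescribed degrees $d_i$. For $X=\mathbb{P}^n$ the expected answer is Fr\"oberg's conjecture. For other varieties one usually specializes the forms to a Noether normalization. This gives an upper bound, but it gives neither a lower bound nor the exact value.

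We obtain the lower bound by allowing the forms to have matrices as coefficients. We obtain the exact value, in almost the whole range where there are no Koszul relations, from a valuation along a flag of subvarieties. We first recall what is known about the problem and about these two tools.

\subsection{Ideals of general forms}

\subsubsection{Polynomial rings}
Let $P=\K[x_0,\ldots,x_n]$. Fr\"oberg \cite{Fr} conjectured that the quotient by general forms has Hilbert series
\[
\Big[(1-T)^{-n-1}\prod_{i=1}^r(1-T^{d_i})\Big],
\]
where the brackets delete all terms from the first non-positive one onwards. This holds for $n=1$ \cite{Fr}, for $n=2$ by Anick \cite{An}, and for $r\le n+2$ in characteristic zero by Stanley \cite{St}.

For forms of the same degree $d$, Hochster and Laksov \cite{HL} proved the formula in degree $d+1$. Boij, Dannetun and Lundqvist \cite{BDL} proved it in degree $d+2$ for $d>2$, and up to degree $2d-1$ when the number of variables is large with respect to $d$. Further ranges are due to Nenashev \cite{Ne} and to Blomenhofer and Casarotti \cite{BC}.

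\subsubsection{Other graded rings}
Fr\"oberg and Lundqvist \cite{FL} discuss the same question in several other ambient algebras. For arbitrary standard graded rings, the closest work we know is that of Brenner and Fischbacher-Weitz \cite{BF}. They turn a degree bound for membership in an ideal of general forms in $P$ into bounds for membership in the tight closure and the Frobenius closure in $R$. In that work the information passes from $P$ to $R$.

\subsubsection{Powers of general forms}
Nicklasson \cite{Ni} conjectured that the $k$-th powers of general forms of degree $a\ge2$ give the same Hilbert series as general forms of degree $ka$. Partial results follow from \cite{Ne}, and Dinh and Ha \cite{DH} obtain others with the Frobenius map.

By apolarity \cite{EI}, results on fat points give information on powers of linear forms, and hence on both conjectures. For forms of equal degree this applies when $r$ is an $n$-th power, by \'Evain \cite{Ev}. It applies to leading order when $r\ge3^n$, by the theorem of OpenAI on multipoint Seshadri constants in the form given by Ito \cite{It}. Linear forms cannot serve in general, since their powers often have a larger Hilbert function than general forms.

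\subsection{Commutative and non-commutative rank}

Consider a matrix whose entries depend linearly on some parameters. If we substitute $q\times q$ matrices for the parameters and divide the resulting rank by $q$, we may get more than the rank at a general scalar point. The largest value so obtained is the non-commutative rank. It is governed by subspaces which are mapped into a subspace of smaller dimension for all values of the parameters \cite{FR}, and such subspaces can be searched for with Wong sequences \cite{IKQS}.

We show that the two ranks agree up to an error of lower order when the parameters are the coefficients of one form acting by multiplication (Theorem~\ref{Thm:Matrix}). Thus a general form is nearly as good as any square matrix of forms. This is useful because a matrix of forms can be a $k$-th root of a given form, or can represent a function on a finite cover of $\mathbb{P}^n$.

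\subsection{General forms on a projective variety}

Let $X$ be an embedded projective variety of dimension $n\ge1$ and degree $\delta$, with homogeneous coordinate ring $R$. For $\dd=(d_1,\ldots,d_r)$ we write $H_R(\dd;e)$ for the dimension of $(R/(f_1,\ldots,f_r))_e$, where the $f_i\in R_{d_i}$ are general.

\subsubsection{Independence of the variety}
The first result has no restriction on the number of forms or on their degrees.

\begin{IntroThm}[Theorem \ref{Thm:Universal}]\label{I1}
Assume $\operatorname{char}\K=0$. There is a constant $C=C(R,r)$ such that, for all $\dd$ and all $e\ge1$,
\[
|H_R(\dd;e)-\delta H_P(\dd;e)|\le C\,e^{\,n-1/3}.
\]
\end{IntroThm}

The error should be compared with $\dim R_e$, which has order $e^n$. So, to leading order, Fr\"oberg's formula holds on one variety of dimension $n$ if and only if it holds on all of them.

\subsubsection{The exact Hilbert function}
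The Koszul relations among the $f_i$ have degree at least $2\min d_i$. We determine the Hilbert function in almost the whole range below this degree.

\begin{IntroThm}[Theorem \ref{Thm:MaxRank}]\label{I2}
Let $\K$ have any characteristic. For every $\varepsilon>0$ there is $d_0=d_0(R,\varepsilon)$ with the following property. If $d=\min d_i\ge d_0$ and $e\le(2-\varepsilon)d$, then
\[
H_R(\dd;e)=\max\Big\{0,\ \dim R_e-\sum_{i=1}^r\dim R_{e-d_i}\Big\}.
\]
\end{IntroThm}

The point of the theorem is that $X$ is arbitrary: it need not be smooth, normal or Cohen--Macaulay, and it need not have any automorphisms. The bound $d_0$ does not depend on $r$. Irreducibility cannot be dropped (Example~\ref{Ex:Reducible}).

\begin{IntroCor}[Corollary \ref{Cor:Series}]
If $d=\min d_i$ is large enough in terms of $R$, and more than $2^n$ of the $d_i$ are equal to $d$, then the quotient of $R$ by general forms has Hilbert series
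\[
\Big[\prod_{i=1}^r(1-T^{d_i})\sum_{t\ge0}(\dim R_t)\,T^t\Big].
\]
\end{IntroCor}

\subsubsection{Nicklasson's conjecture}

\begin{IntroThm}[Theorem \ref{Thm:Powers}]\label{I3}
Assume $\operatorname{char}\K=0$ and fix positive integers $k_1,\ldots,k_r$. There is a constant $C$, depending only on $R$ and the $k_i$, such that for general forms $g_i\in R$ of any degrees $a_i\ge 1$ and every $e\ge1$,
\[
0\le\dim\big(R/(g_1^{k_1},\ldots,g_r^{k_r})\big)_e-H_R(k_1a_1,\ldots,k_ra_r;e)\le C\,e^{\,n-1/3}.
\]
\end{IntroThm}

For $R=P$ this is Nicklasson's conjecture to leading order, for fixed exponents and growing degrees, with any number of variables and of forms. The proof compares the two Hilbert functions directly and does not assume Fr\"oberg's conjecture. For more than $2^n$ powers of the same degree we also get exact equality in all but a vanishing proportion of the degrees in which the predicted Hilbert function is positive (Corollary~\ref{Cor:Powers}).

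We do not prove Fr\"oberg's conjecture or Nicklasson's conjecture in full. Beyond the range of Theorem~\ref{I2}, our results compare Hilbert functions, up to the stated error, without computing them.

\subsection{Outline of the article}

Section~\ref{Sec:Setup} fixes the notation. In Section~\ref{Sec:Matrix} we compare forms with matrices of forms, and in Section~\ref{Sec:Universal} we deduce Theorem~\ref{I1}.

The next three sections are independent of this comparison and of the characteristic. In Section~\ref{Sec:Strata} we show that an unexpected cokernel produces a subspace whose square generates too little. Section~\ref{Sec:Growth} bounds such squares from below, and Section~\ref{Sec:MaxRank} contains the proof of Theorem~\ref{I2}. Powers are treated in Section~\ref{Sec:Powers} and examples in Section~\ref{Sec:Examples}.

\section{Graded domains and general forms}\label{Sec:Setup}

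\subsection{Conventions}

Let $n\ge1$, let $P=\K[x_0,\ldots,x_n]$ have the standard grading, and let $\mm=(x_0,\ldots,x_n)$. We put $p(t)=\dim P_t$, so that $p(t)=0$ for $t<0$. The product of two subspaces of an algebra is the span of the products of their elements.

\begin{definition}
A graded domain $R=\bigoplus_{t\ge0}R_t$ with $R_0=\K$ is \emph{admissible} if it contains $P$ as a graded subring and is a finite $P$-module. Its rank over $P$ is denoted by $\delta=\delta(R)$, and we put $h(t)=\dim R_t$.
\end{definition}

The homogeneous coordinate ring of a projective variety of dimension $n$ is admissible by Noether normalization, and $\delta$ is its degree. The section ring of an ample and globally generated line bundle is admissible as well. All our results hold for admissible rings.

Let $R\subseteq R'$ be admissible, with the same subring $P$, and let $q=\delta(R')/\delta(R)$. The field $\Quot R'$ has a basis over $\Quot R$ consisting of homogeneous elements of $R'$. After multiplying by powers of $x_0$ we may assume that they have the same degree $a$. This gives an inclusion
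\begin{equation}\label{Eq:Free}
R(-a)^{q}\subseteq R'
\end{equation}
whose cokernel is a torsion module, and so has Hilbert function $O(t^{n-1})$. Applied to $P\subseteq R$, this shows that
\begin{equation}\label{Eq:Hilb}
h(t)\ge\delta\,p(t-a)\quad\text{and}\quad h(t)=\delta\,p(t)+O(t^{n-1}).
\end{equation}

\subsection{Generic Hilbert functions}

Let $\dd=(d_1,\ldots,d_r)$ be positive integers. We view $f\in\prod_iR_{d_i}$ as a homomorphism $\bigoplus_iR(-d_i)\to R$. Let $H_R(\dd;e)$ and $Z_R(\dd;e)$ be the minimal dimensions of its cokernel and of its kernel in degree $e$. Both minima are attained on the same dense open set, and
\begin{equation}\label{Eq:HZ}
H_R(\dd;e)=h(e)-\sum_{i=1}^rh(e-d_i)+Z_R(\dd;e).
\end{equation}

\subsection{Kernels of homogeneous matrices}

For a homogeneous homomorphism $\varphi\colon M\to N$ of graded modules we put $z(\varphi;e)=\dim(M_e\cap\ker\varphi)$.

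\begin{lemma}\label{Lem:Kernel}
Let $M$ and $N$ be graded free $R$-modules of finite rank. Assume that $M$ has rank $\mu$ and is generated in non-negative degrees, and let $e\ge1$.
\begin{enumerate}
\item[i)] If $e'\ge e$, then $0\le z(\varphi;e')-z(\varphi;e)\le\dim M_{e'}-\dim M_e$.
\item[ii)] If $R\subseteq R'$ are admissible, then
\[
z(\varphi\otimes_RR';e)/\delta(R')=z(\varphi;e)/\delta(R)+O(e^{n-1}).
\]
\item[iii)] If $B$ is an injective homogeneous endomorphism of $M$ of degree $b\ge 0$, then $z(\varphi B;e)=z(\varphi;e)+O(e^{n-1})$.
\end{enumerate}
The implied constants depend only on $R$, $R'$, $\mu$ and $b$.
\end{lemma}

\begin{proof}
Multiplication by $x_0$ is injective on the kernel and on the image of $\varphi$. Both therefore have non-decreasing Hilbert functions, which gives i).

For ii) we use \eqref{Eq:Free}. The kernel of $\varphi\otimes R'$ meets the submodule $M\otimes R(-a)^q$ in $(\ker\varphi)(-a)^q$. This submodule has codimension $O(e^{n-1})$ in degree $e$. By i) and \eqref{Eq:Hilb}, the shift by $a$ changes the dimension by $O(e^{n-1})$.

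Finally, $B$ identifies $M_e\cap\ker\varphi B$ with $B(M_e)\cap\ker\varphi$, and $B(M_e)$ has codimension $O(e^{n-1})$ in $M_{e+b}$. So iii) follows from i).
\end{proof}

\section{Matrices of forms}\label{Sec:Matrix}

In this section and the next, $\K$ has characteristic zero.

Let $M$ and $N$ be graded free $P$-modules of finite rank, with $M$ of rank $\mu$ and generated in non-negative degrees. Let $\alpha,\beta\colon M\to N$ be homomorphisms of degrees $0$ and $-d$, where $d\ge1$. Each form $g\in P_d$ gives a homomorphism $\alpha+g\beta$ of degree zero.

More generally, let $0\ne w\in P_c$, and let $G$ be a $q\times q$ matrix with entries in $w^{-1}P_{d+c}$. Then we have the homomorphism of degree zero
\[
\varphi_G=\alpha\otimes1+\beta\otimes G\colon\ M\otimes\K^q\longrightarrow w^{-1}N\otimes\K^q.
\]

\begin{theorem}\label{Thm:Matrix}
There is a constant $C$, depending only on $n$ and $c$, such that for every $e\ge1$ there exists $g\in P_d$ with
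\[
z(\alpha+g\beta;e)\le\frac1q\,z(\varphi_G;e)+C\mu\,e^{\,n-1/3}.
\]
\end{theorem}

\subsection{Derivatives of the generic kernel}

Let $g=\sum_uc_uu$, where $u$ runs over the monomials of degree $d$ and the $c_u$ are indeterminates. Put $F=\K(c_u)$, and denote extension of scalars to $F$ by a subscript. We consider
\[
\varphi=\alpha+g\beta\colon M_F\to N_F.
\]
The dimension $z(\varphi;e)$ over $F$ is the minimum of the corresponding dimensions for the specializations of $g$ to $P_d$. So it suffices to bound $z(\varphi;e)$.

For $b=\sum b_uu\in P_d$, the derivation $D_b=\sum b_u\,\partial/\partial c_u$ acts coefficientwise on $M_F$ and $N_F$. These operators preserve degrees, are $P$-linear and commute with each other. They satisfy
\begin{equation}\label{Eq:Comm}
D_b\varphi-\varphi D_b=b\beta.
\end{equation}
For $j\ge0$, let $O_j$ be the $F$-span of all elements $D_{b_1}\cdots D_{b_i}v$ with $0\le i\le j$ and $v\in\ker\varphi$. We get a chain of graded $P_F$-submodules
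\[
\ker\varphi=O_0\subseteq O_1\subseteq O_2\subseteq\ldots\subseteq M_F.
\]

\begin{lemma}\label{Lem:Exchange}
Let $v'=D_{b_1}\cdots D_{b_j}v$ with $v\in\ker\varphi$. For all $b,b'\in P_d$,
\[
bD_{b'}v'-b'D_bv'\in\mm^{d-1}O_j.
\]
\end{lemma}

\begin{proof}
For $x,y\in P_1$ and $u\in P_{d-1}$, put $\nabla=xD_{yu}-yD_{xu}$. By \eqref{Eq:Comm}, this operator commutes with $\varphi$, so it preserves $\ker\varphi$. It also commutes with all the $D_b$. Hence $\nabla v'\in O_j$.

One can pass between any two factorizations of a monomial of degree $2d$ into two monomials of degree $d$ by exchanging one pair of variables at a time. So the kernel of the multiplication $P_d\otimes P_d\to P_{2d}$ is spanned by the tensors
\[
xu'\otimes yu-yu'\otimes xu,\qquad x,y\in P_1,\quad u,u'\in P_{d-1}.
\]
The linear map $b\otimes b'\mapsto bD_{b'}v'$ sends such a tensor to $u'\nabla v'\in\mm^{d-1}O_j$. Since $b\otimes b'-b'\otimes b$ lies in the kernel of the multiplication, the lemma follows.
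\end{proof}

The case $j=0$ of the next statement is the classical first-order property of a matrix of maximal rank in a linear family, see \cite{Fl}. The chain $(O_j)$ plays the role of the Wong sequences of \cite{IKQS}.

\begin{proposition}\label{Prop:Wong}
For all $j\ge0$ we have $\mm^{d+j}\beta(O_j)\subseteq\varphi(O_{j+1})$.
\end{proposition}

\begin{proof}
Let $v\in\ker\varphi$ and $b_0,\ldots,b_j\in P_d$. Applying $D_{b_0}\cdots D_{b_j}$ to the equation $\varphi(v)=0$ gives
\begin{equation}\label{Eq:Leibniz}
\varphi(D_{b_0}\cdots D_{b_j}v)+\sum_{i=0}^jb_i\,\beta\Big(\prod_{l\ne i}D_{b_l}\,v\Big)=0.
\end{equation}
This proves the claim for $j=0$.

Let $j\ge1$. By Lemma~\ref{Lem:Exchange}, applied to $v'=\prod_{l\ne0,i}D_{b_l}v$, the summands with indices $0$ and $i$ in \eqref{Eq:Leibniz} are congruent modulo $\mm^{d-1}\beta(O_{j-1})$. Therefore
\[
(j+1)\,b_0\,\beta(D_{b_1}\cdots D_{b_j}v)\in\varphi(O_{j+1})+\mm^{d-1}\beta(O_{j-1}).
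\]
Since $j+1$ is invertible in $\K$, we get
\[
\mm^d\beta(O_j)\subseteq\varphi(O_{j+1})+\mm^{d-1}\beta(O_{j-1}).
\]
Now multiply by $\mm^j$ and use the claim for $j-1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Matrix}}

Put $\ell=\lceil e^{1/3}\rceil$ and $L=\ell(\ell+c)$. Define $e_0=e$ and $e_{j+1}=e_j+j+c$, so that $e_\ell\le e+L$. Let $o_j$ be the dimension over $F$ of the component of degree $e_j$ of $O_j$. We have $o_0\ge0$ and $o_\ell\le\mu\,p(e+L)$. Hence there is $j<\ell$ with
\[
o_{j+1}-o_j\le\mu\,p(e+L)/\ell.
\]

Consider the subspaces
\[
U=x_0^j\,(O_j)_{e_j}\subseteq(M_F)_{e_j+j},\qquad V=\varphi\big((O_{j+1})_{e_{j+1}}\big)\subseteq(N_F)_{e_{j+1}}.
\]
Their dimensions are $o_j$ and $o_{j+1}-z(\varphi;e_{j+1})$. By Proposition~\ref{Prop:Wong} we have $P_{d+c}\,\beta(U)\subseteq V$. Clearly $w\varphi(U)\subseteq V$, and since $\alpha=\varphi-g\beta$ we also have $w\alpha(U)\subseteq V$.

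It follows that $w\varphi_G$ maps $U\otimes\K^q$ into $V\otimes\K^q$. The dimension of the kernel of $\varphi_G$ is not changed by extension of scalars, so
\[
\frac1q\,z(\varphi_G;e_j+j)\ge\dim U-\dim V\ge z(\varphi;e_{j+1})-\mu\,p(e+L)/\ell.
\]

We apply Lemma~\ref{Lem:Kernel}~i) on both sides; its proof is valid over $F$. The differences $p(t+1)-p(t)$ are non-decreasing in $t$, so
\[
\dim M_{e_j+j}-\dim M_e\le\mu\,\big(p(e+L)-p(e)\big).
\]
We conclude that
\[
z(\varphi;e)\le\frac1q\,z(\varphi_G;e)+\mu\Big(\frac{p(e+L)}{\ell}+p(e+L)-p(e)\Big).
\]
As $L=O(e^{2/3})$, the expression in parentheses is $O(e^{n-1/3})$. \qed

\section{Independence of the variety}\label{Sec:Universal}

\begin{theorem}\label{Thm:Universal}
Let $\operatorname{char}\K=0$ and let $R$ be admissible. For all $\dd=(d_1,\ldots,d_r)$ and all $e\ge1$,
\[
H_R(\dd;e)=\delta(R)\,H_P(\dd;e)+O(e^{n-1/3}),
\]
with an implied constant depending only on $R$ and $r$.
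\end{theorem}

\begin{proof}
By \eqref{Eq:Hilb} and \eqref{Eq:HZ}, it suffices to prove the same statement with $Z$ in place of $H$. We fix $\dd$ and $e$ and omit them from the notation.

\smallskip
\noindent\emph{Step 1. Reduction to a Galois extension.}
For admissible rings $R\subseteq R'$, forms in $R$ are special forms in $R'$. So Lemma~\ref{Lem:Kernel}~ii) gives
\begin{equation}\label{Eq:Easy}
Z_{R'}/\delta(R')\le Z_R/\delta(R)+O(e^{n-1}).
\end{equation}

Let $F_0\subseteq F_1$ be the fields of homogeneous fractions of degree zero of $P$ and $R$. Then $\Quot P=F_0(x_0)$ and $\Quot R=F_1(x_0)$. Let $F_2/F_0$ be a Galois closure of $F_1/F_0$, with group $\Gamma$ of order $q$. The conjugates of $R$ in $F_2[x_0]$ generate an admissible ring $R'$ of rank $q$, on which $\Gamma$ acts by graded $P$-algebra automorphisms.

Applying \eqref{Eq:Easy} to $P\subseteq R$ and to $R\subseteq R'$, we see that it remains to prove
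\begin{equation}\label{Eq:Hard}
Z_P\le Z_{R'}/q+O(e^{n-1/3}).
\end{equation}

\smallskip
\noindent\emph{Step 2. Forms on the cover as matrices.}
The finite group $\Gamma^r$ acts linearly on $\prod_iR'_{d_i}$. So we can choose $f_i\in R'_{d_i}$ such that \emph{every} tuple $(\gamma_1f_1,\ldots,\gamma_rf_r)$, with $\gamma_i\in\Gamma$, has a kernel of dimension $Z_{R'}$ in degree $e$.

Choose $b_1,\ldots,b_q\in R'$, homogeneous of the same degree, forming a basis of $\Quot R'$ over $\Quot P$. Choose also a non-zero form $w\in P$ with $wR'\subseteq\bigoplus_jPb_j$. These choices depend only on $R'$.

Let $G_i$ be the matrix of multiplication by $f_i$ in the basis $(b_j)$. Its entries lie in $w^{-1}P_{d_i+\deg w}$. The matrix $B=(\gamma b_j)_{\gamma,j}$ has non-zero determinant, and
\[
BG_i=\operatorname{diag}(\gamma f_i)_{\gamma\in\Gamma}\cdot B.
\]

Let $G_i$ act on the $i$-th factor of $E_0=(\K^q)^{\otimes r}$, and consider
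\[
\varphi_0=(G_1,\ldots,G_r)\colon\ \bigoplus_{i=1}^rP(-d_i)\otimes E_0\longrightarrow w^{-1}P\otimes E_0.
\]
Let $\Phi$ be the direct sum over $\Gamma^r$ of the homomorphisms $(\gamma_1f_1,\ldots,\gamma_rf_r)$ of free $R'$-modules. Over $R'$ we have
\[
B^{\otimes r}\circ\varphi_0=\Phi\circ\big(B^{\otimes r}\oplus\ldots\oplus B^{\otimes r}\big).
\]
The map $B^{\otimes r}$ is injective, and $z(\Phi;e)=q^rZ_{R'}$ by the choice of the $f_i$. Parts ii) and iii) of Lemma~\ref{Lem:Kernel} now give
\begin{equation}\label{Eq:Start}
z(\varphi_0;e)=q^{r-1}Z_{R'}+O(e^{n-1}).
\end{equation}

\smallskip
\noindent\emph{Step 3. Removing the tensor factors.}
Let $E_i$ be the tensor product of the last $r-i$ factors of $E_0$. We choose successively forms $g_i\in P_{d_i}$, and put
\[
\varphi_i=(g_1,\ldots,g_i,G_{i+1},\ldots,G_r)\colon\ \bigoplus_{l=1}^rP(-d_l)\otimes E_i\longrightarrow w^{-1}P\otimes E_i.
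\]
To choose $g_i$, we apply Theorem~\ref{Thm:Matrix} to these two free modules, with
\[
\alpha=(g_1,\ldots,g_{i-1},0,G_{i+1},\ldots,G_r),\qquad\beta=(0,\ldots,0,1,0,\ldots,0),\qquad G=G_i,
\]
where the entry $1$ is in position $i$. Since $G_i$ acts on a tensor factor of its own, the map $\varphi_G$ is $\varphi_{i-1}$. The theorem provides $g_i$ with
\[
z(\varphi_i;e)\le z(\varphi_{i-1};e)/q+O(e^{n-1/3}).
\]
The last map $\varphi_r$ is a tuple of forms in $P$, so $Z_P\le z(\varphi_r;e)$. Together with \eqref{Eq:Start}, this proves \eqref{Eq:Hard}.
\end{proof}

\section{Catalecticant strata}\label{Sec:Strata}

In Sections~\ref{Sec:Strata}--\ref{Sec:MaxRank} the characteristic of $\K$ is arbitrary, and $R$ is admissible.

Fix $e$ and degrees $d_1,\ldots,d_r\le e$, and put $m_i=e-d_i$. For a non-zero linear functional $\psi\in R_e^*$ and $0\le t\le e$, we set
\[
J_t(\psi)=\{u\in R_t\mid\psi(uR_{e-t})=0\},\qquad s_\psi(t)=h(t)-\dim J_t(\psi).
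\]
Thus $s_\psi(t)=s_\psi(e-t)$ is the rank of the pairing $(u,v)\mapsto\psi(uv)$ on $R_t\times R_{e-t}$. For $t+t'\le e$ we have $J_t(\psi)R_{t'}\subseteq J_{t+t'}(\psi)$.

We say that $\psi$ \emph{annihilates} $f\in\prod_iR_{d_i}$ if it vanishes on $\sum_if_iR_{m_i}$. This means that $f_i\in J_{d_i}(\psi)$ for all $i$. So the tuples annihilated by $\psi$ form a linear subspace of codimension
\[
\sigma(\psi)=\sum_{i=1}^rs_\psi(m_i).
\]
The level sets of the map $[\psi]\mapsto(s_\psi(0),\ldots,s_\psi(e))$ divide the projective space of lines in $R_e^*$ into finitely many locally closed subsets. We call them \emph{strata}.

The next lemma uses the description of tangent spaces to such loci which, for polynomial rings, is due to Iarrobino and Kanev \cite[Chapter 3]{IK}.

\begin{lemma}\label{Lem:Strata}
Let $\mathcal B$ be a union of strata. Assume that the tuples annihilated by at least one point of $\mathcal B$ are dense in $\prod_iR_{d_i}$. Then there is $[\psi]\in\mathcal B$ such that, for all $0\le m\le e/2$,
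\[
\codim\big(J_m(\psi)^2R_{e-2m}\subseteq R_e\big)>\sigma(\psi).
\]
\end{lemma}

\begin{proof}
Over a stratum $Y$, the pairs $([\psi],f)$ such that $\psi$ annihilates $f$ form a vector bundle of rank $\sum_ih(d_i)-\sigma$, where $\sigma$ is the value of $\sigma(\psi)$ on $Y$. For some non-empty stratum $Y\subseteq\mathcal B$, this bundle has dense image in $\prod_iR_{d_i}$. Hence $\dim Y\ge\sigma$. The affine cone over $Y$ then has a point $\psi\ne0$ whose Zariski tangent space has dimension at least $\sigma+1$.

Let $\psi'\in R_e^*$ be a tangent vector at $\psi$, and let $s=s_\psi(m)$. The minors of size $s+1$ of the pairing on $R_m\times R_{e-m}$ vanish on the cone. Choose bases in which the matrix of $\psi$ is $\left(\begin{smallmatrix}I_s&0\\0&0\end{smallmatrix}\right)$. Differentiating these minors in the direction $\psi'$ shows that the lower right block of $\psi'$ is zero.

So every tangent vector vanishes on $J_m(\psi)J_{e-m}(\psi)$. This space contains $J_m(\psi)^2R_{e-2m}$, and the inequality follows.
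\end{proof}

\section{The growth of squares}\label{Sec:Growth}

We need two lower bounds for spaces of the form $U^2R_{e-2m}$ with $U\subseteq R_m$. The first holds on any variety, but is too weak when $U$ is almost all of $R_m$. The second treats this case in the polynomial ring.

\subsection{Newton--Okounkov bodies}

The use of the Brunn--Minkowski inequality for products of subspaces follows Kaveh and Khovanskii \cite{KK}.

Let $X=\operatorname{Proj}R$. A flag of subvarieties, all smooth at a smooth point of $X$, defines a surjective valuation $\nu\colon\K(X)^*\to\Z^n$ with one-dimensional leaves. For $0\ne u\in R_t$ we write $\nu(u)$ for $\nu(u/x_0^t)$. For a subspace $U\subseteq R_t$, the set $\nu(U)$ of values of its non-zero elements has $\dim U$ elements.

The semigroup of all pairs $(t,\nu(u))$ generates $\Z^{n+1}$ as a group. Let $\Delta$ be the closed convex hull of the points $\nu(u)/t$, $t\ge1$. We use two facts from \cite[Sections 1 and 2]{KK}; see also \cite[Sections 1 and 2]{LM}.
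\begin{enumerate}
\item[(N1)] $\Delta$ is a convex body of volume $v=\lim h(t)/t^n=\delta/n!$.
\item[(N2)] If $\Delta'$ is a convex body contained in the interior of $\Delta$, then $\Z^n\cap t\Delta'\subseteq\nu(R_t)$ for all large $t$.
\end{enumerate}

\begin{proposition}\label{Prop:BM}
Let $0<\varepsilon,\eta<1$. For all large $e$ the following holds. If $0\le 2m\le(1-\varepsilon)e$, if $\eta\le\theta\le1$, and if $U\subseteq R_m$ has codimension at most $\theta h(m)$, then $U^2R_{e-2m}$ has codimension at most $\theta h(e)$ in $R_e$.
\end{proposition}

\begin{proof}
We may assume $\theta<1$, so that $U\ne0$. Put
\[
t=e-2m,\qquad y=(1-\theta)^{1/n},\qquad\gamma=\tfrac{\varepsilon}{3}\big(1-(1-\eta)^{1/n}\big).
\]
Then $t\ge\varepsilon e$ and $(1-y)t\ge3\gamma e$.

Choose convex bodies $\Delta''\subseteq\Delta'\subseteq\Delta$, each contained in the interior of the next, with $\vol\Delta''\ge(1-\gamma)^nv$. If $e$ is large, then
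\[
\Z^n\cap t\Delta'\subseteq\nu(R_t)\quad\text{and}\quad t\Delta''+[-1,2]^n\subseteq t\Delta'.
\]

Let $Q$ be the union of the disjoint cubes $2b+[0,2)^n$ with $b\in\nu(U)$. Its volume is $2^n\dim U$. Rounding down all coordinates sends a point of $Q+t\Delta''$ to a point $2b+b'$ with $b\in\nu(U)$ and $b'\in\Z^n\cap t\Delta'$. Such a point lies in $\nu(U^2R_t)$. Hence $\dim U^2R_t\ge\vol(Q+t\Delta'')$, and the Brunn--Minkowski inequality gives
\[
(\dim U^2R_t)^{1/n}\ge2(\dim U)^{1/n}+(1-\gamma)v^{1/n}t.
\]

By \eqref{Eq:Hilb} we have $(\dim U)^{1/n}\ge y\,h(m)^{1/n}\ge y\,v^{1/n}(m-a)$. Since $2ym+t=ye+(1-y)t$, we get for $e\ge2a/\gamma$
\[
\Big(\frac{\dim U^2R_t}{v}\Big)^{1/n}\ge ye+(1-y)t-\gamma e-2a\ge(y+\gamma)e\ge y(1+\gamma)e.
\]
Finally $h(e)\le v(1+\gamma)^ne^n$ for large $e$. Therefore $\dim U^2R_t\ge(1-\theta)h(e)$.
\end{proof}

\subsection{Subspaces of small codimension}

\begin{proposition}\label{Prop:Lex}
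For $0<\varepsilon<1$ there are $\eta_0>0$ and $m_*$ with the following property. If $m\ge m_*$, if $2m\le(1-\varepsilon)e$, if $0\le\theta\le\eta_0$, and if $U\subseteq P_m$ has codimension at most $\theta p(m)$, then $U^2P_{e-2m}$ has codimension at most $(1-\varepsilon/2)\,\theta\,p(e)$ in $P_e$.
\end{proposition}

\begin{proof}
We take $\eta_0<1$, so $U\ne0$. Fix a monomial order. Let $\mathfrak a$ be the ideal generated by the leading monomials of the elements of $U$, and let $H$ be the Hilbert function of $P/\mathfrak a$. Then $H(m)\le\theta p(m)$.

\smallskip
\noindent\emph{Step 1. A bound for $H(t)$ when $t\ge m$.}
By Macaulay's theorem \cite[Section 4.2]{BrH}, an ideal generated by a given number of independent forms of degree $m$ is smallest, in each degree, when these forms are a lexicographic segment. So for this step we may assume that $\mathfrak a$ is generated by such a segment.

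Let $j$ be the smallest exponent of $x_0$ in the segment. Then
\[
1-\theta\le\frac{p(m-j)}{p(m)}\le\frac{m-j+n}{m+n},\qquad\text{so}\qquad j\le\theta(m+n).
\]
Every monomial of degree $t\ge m$ divisible by $x_0^{j+1}$ lies in $\mathfrak a$. For $i\le j$, the number of monomials of degree $t$ outside $\mathfrak a$ with $x_0$-exponent $i$ is $H_i(t-i)$. Here $H_i$ is the Hilbert function of a quotient of $\K[x_1,\ldots,x_n]$ by a monomial ideal.

Any such function satisfies $(l+1)H_i(l+1)\le(l+n)H_i(l)$. To see this, count the pairs $(u,x_ku)$ of monomials outside the ideal, with $\deg u=l$, giving each pair as weight the exponent of $x_k$ in $x_ku$. It follows that
\[
H_i(t-i)\le H_i(m-i)\prod_{k=1}^{n-1}\frac{t-i+k}{m-i+k}\le H_i(m-i)\Big(\frac{t+n}{m-j+1}\Big)^{n-1}.
\]
Summing over $i$ and using $p(m)/p(t)\le\big((m+n)/(t+n)\big)^n$, we obtain
\[
\frac{H(t)}{p(t)}\le\theta\,\Big(\frac{m+n}{m-j+1}\Big)^{n-1}\frac{m+n}{t+n}.
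\]

Suppose now that $t\ge(e-n-1)/2$. Then $t+n\ge m/(1-\varepsilon)$, and in particular $t\ge m$ if $m_*$ is large. For $\eta_0$ small and $m_*$ large, the last inequality therefore gives
\begin{equation}\label{Eq:Decay}
H(t)\le(1-\varepsilon/2)\,\theta\,p(t)\qquad\text{for all }t\ge(e-n-1)/2.
\end{equation}

\smallskip
\noindent\emph{Step 2. Squares.}
Every monomial of degree $e$ can be written uniquely as $u^2u'$ with $u'$ square-free, and then $\deg u\ge(e-n-1)/2$. If $u\in\mathfrak a$, then $u^2u'$ is the leading monomial of an element of $U^2P_{e-2m}$. For each fixed $u'$, the proportion of the monomials $u$ which are not in $\mathfrak a$ is at most $(1-\varepsilon/2)\theta$, by \eqref{Eq:Decay}. This proves the proposition.
\end{proof}

\section{Maximal rank}\label{Sec:MaxRank}

We keep the notation of Section~\ref{Sec:Strata} and put $A=\sum_ih(m_i)$. For a fixed $0<\varepsilon<1$ we consider the conditions
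\begin{equation}\label{Eq:Range}
0\le2m_i\le(1-\varepsilon)e\quad\text{for all }i,\qquad\text{and}\qquad A\ge h(e).
\end{equation}
Below, ``large $e$'' means large in terms of $R$ and $\varepsilon$ only.

\subsection{Functionals of small rank}

Forms taken from $P$ need not generate $R_e$ under \eqref{Eq:Range}. They are nevertheless general enough to rule out functionals of small rank.

\begin{proposition}\label{Prop:Small}
There is $0<\eta<1$, depending only on $R$ and $\varepsilon$, such that the following holds for all large $e$. Under \eqref{Eq:Range}, a general tuple in $\prod_iR_{d_i}$ is not annihilated by any $\psi\ne0$ with $\sigma(\psi)\le\eta A$.
\end{proposition}

\begin{proof}
Let $b_1,\ldots,b_N$ be homogeneous generators of the $P$-module $R$, of degrees $a_j\le a$. Take $\eta_0$ and $m_*$ from Proposition~\ref{Prop:Lex}, and choose $\gamma>0$ with $(1-\gamma)^3\ge1-\varepsilon/2$. By \eqref{Eq:Hilb}, there is $m_0\ge m_*+a$ such that for all $m\ge m_0$,
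\[
\delta\,p(m-a)\ge(1-\gamma)h(m)\quad\text{and}\quad h(m)\ge(1-\gamma)\,\delta\,p(m).
\]
We set $\eta=\min\{\gamma/h(m_0),\ \eta_0/(2\delta)\}$ and assume $e\ge\max\{m_0,2a\}$.

The condition $\sigma(\psi)\le\eta A$ defines a closed subset of projective space. So the tuples annihilated by some point of this subset form a closed set. If the proposition fails, then \emph{every} tuple is annihilated by such a $\psi$. We derive a contradiction from this.

\smallskip
\noindent\emph{Step 1. Indices with small $m_i$ contribute little.}
Since $d_i\ge e/2\ge a$, we have $R_e=P_{m_i}R_{d_i}$. So $s_\psi(m_i)\ge1$ for all $\psi\ne0$, and hence $r\le\eta A$. Let $\Lambda=\{i\mid m_i\ge m_0\}$. Then
\[
\sum_{i\notin\Lambda}h(m_i)\le r\,h(m_0)\le\gamma A.
\]

\smallskip
\noindent\emph{Step 2. Passage to the polynomial ring.}
Take arbitrary $f_i\in P_{d_i}$ for $i\in\Lambda$, and $f_i=0$ otherwise. Let $\psi\ne0$ annihilate this tuple, with $\sigma(\psi)\le\eta A$.

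For some $j$, the functional $\psi_j(u)=\psi(ub_j)$ on $P_{e-a_j}$ is non-zero. It annihilates $(f_i)_{i\in\Lambda}$. Its pairing on $P_{m_i-a_j}\times P_{d_i}$ is a restriction of the pairing of $\psi$ on $R_{m_i}\times R_{d_i}$. Therefore
\[
\sum_{i\in\Lambda}s_{\psi_j}(m_i-a_j)\le\eta A.
\]

One index $j$ occurs for a dense set of tuples in $\prod_{i\in\Lambda}P_{d_i}$. Fix it, and put $e'=e-a_j$ and $m_i'=m_i-a_j$. For $i\in\Lambda$ we have $m_i'\ge m_*$ and $2m_i'\le(1-\varepsilon)e'$. Lemma~\ref{Lem:Strata}, applied to the ring $P$, gives a non-zero $\chi\in P_{e'}^*$ such that
\[
\sigma':=\sum_{i\in\Lambda}s_\chi(m_i')\le\eta A
\]
and
\begin{equation}\label{Eq:Big}
\codim\big(J_{m_i'}(\chi)^2P_{e'-2m_i'}\subseteq P_{e'}\big)>\sigma'\qquad\text{for all }i\in\Lambda.
\end{equation}

\smallskip
\noindent\emph{Step 3. The contradiction.}
By Step 1 and the choice of $m_0$,
\[
A':=\sum_{i\in\Lambda}p(m_i')\ge\frac{(1-\gamma)^2A}{\delta}\ge(1-\gamma)^3p(e)\ge(1-\varepsilon/2)\,p(e').
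\]
Put $\theta=\sigma'/A'$. Since $(1-\gamma)^2\ge1/2$, we have $\theta\le2\delta\eta\le\eta_0$. There is $i\in\Lambda$ with $s_\chi(m_i')\le\theta p(m_i')$. For this index, Proposition~\ref{Prop:Lex} bounds the codimension in \eqref{Eq:Big} by
\[
(1-\varepsilon/2)\,\theta\,p(e')\le\theta A'=\sigma'.
\]
This contradicts \eqref{Eq:Big}.
\end{proof}

\subsection{The Hilbert function}

\begin{proposition}\label{Prop:Onto}
For all large $e$, the conditions \eqref{Eq:Range} imply $H_R(\dd;e)=0$.
\end{proposition}

\begin{proof}
Suppose not. Then every tuple is annihilated by some $\psi\ne0$. For a general tuple we have $\sigma(\psi)>\eta A$, by Proposition~\ref{Prop:Small}. Apply Lemma~\ref{Lem:Strata} to the union of the strata on which $\sigma>\eta A$. We obtain $\psi$ such that $\theta:=\sigma(\psi)/A$ lies in $(\eta,1]$ and
\[
\codim\big(J_{m_i}(\psi)^2R_{e-2m_i}\subseteq R_e\big)>\theta A\qquad\text{for all }i.
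\]
There is an index $i$ with $s_\psi(m_i)\le\theta h(m_i)$. For this index, Proposition~\ref{Prop:BM} bounds the codimension by $\theta h(e)\le\theta A$, a contradiction.
\end{proof}

\begin{theorem}\label{Thm:MaxRank}
Let $R$ be admissible and let $\varepsilon>0$. There is $d_0$ such that, for all $r$, all $\dd$ with $d=\min d_i\ge d_0$, and all $e\le(2-\varepsilon)d$,
\[
H_R(\dd;e)=\max\Big\{0,\ h(e)-\sum_{i=1}^rh(e-d_i)\Big\}.
\]
\end{theorem}

\begin{proof}
We may assume $\varepsilon<1$ and $e\ge d$, and we discard the forms of degree larger than $e$. Then
\[
2m_i\le2(e-d)\le(1-\varepsilon/2)e.
\]
If $A\ge h(e)$, the claim is Proposition~\ref{Prop:Onto} with $\varepsilon/2$ in place of $\varepsilon$.

If $A<h(e)$, we add $h(e)-A$ general forms of degree $e$. By the first case, the enlarged tuple generates $R_e$. Hence $H_R(\dd;e)\le h(e)-A$. The opposite inequality follows from \eqref{Eq:HZ}.
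\end{proof}

\begin{coro}\label{Cor:Series}
There is $d_0$, depending only on $R$, with the following property. If $d=\min d_i\ge d_0$ and more than $2^n$ of the $d_i$ are equal to $d$, then the quotient of $R$ by general forms vanishes in all degrees $e\ge 2d-1$, and its Hilbert series is
\[
\Big[\prod_{i=1}^r(1-T^{d_i})\sum_{t\ge0}h(t)T^t\Big].
\]
\end{coro}

\begin{proof}
Choose $0<\varepsilon<1$ with $(2^n+1)(1-\varepsilon)^n>(2-\varepsilon)^n$, and put $e_1=\lfloor(2-\varepsilon)d\rfloor$. For $e\le e_1$, the coefficient of $T^e$ in the series inside the brackets is $h(e)-\sum_ih(e-d_i)$. By \eqref{Eq:Hilb}, this coefficient is negative for $e=e_1$ when $d$ is large.

So Theorem~\ref{Thm:MaxRank} gives the stated Hilbert function up to the first non-positive coefficient, and shows that the quotient vanishes in that degree. We may assume that $R_{t+1}=P_1R_t$ for all $t\ge d_0$. Then the quotient vanishes in all higher degrees as well.
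\end{proof}

\section{Powers of general forms}\label{Sec:Powers}

In this section $\K$ has characteristic zero. Fix positive integers $k_1,\ldots,k_r$, and assume that $d_i=k_ia_i$. We denote by $H^{\mathrm{pow}}_R(\dd;e)$ the minimal dimension of $(R/(g_1^{k_1},\ldots,g_r^{k_r}))_e$ for $g_i\in R_{a_i}$. It is attained by general $g_i$.

\subsection{Matrix roots}

The following construction is classical in the theory of generalized Clifford algebras, see \cite{Ch,BaH}.

\begin{lemma}\label{Lem:Root}
For every $f\in P_{ka}$ there is a square matrix $G$ with entries in $P_a$ such that $G^k=f\cdot\mathrm{Id}$.
\end{lemma}

\begin{proof}
We may assume $k\ge2$. Powers of linear forms span $P_{ka}$, so we can write $f=u_1^k+\ldots+u_s^k$ with $u_i\in P_a$.

Let $\zeta$ be a primitive $k$-th root of unity. Let $S$ and $Y$ be $k\times k$ matrices with $S^k=Y^k=1$ and $YS=\zeta SY$, namely a cyclic shift and a diagonal matrix. On $(\K^k)^{\otimes s}$ we put
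\[
E_i=Y^{\otimes(i-1)}\otimes S\otimes1^{\otimes(s-i)}.
\]
Then $E_i^k=1$, and $E_jE_i=\zeta E_iE_j$ for $i<j$. The Gaussian binomial coefficients $\binom{k}{l}_\zeta$ vanish for $0<l<k$. By induction on $s$, the matrix $G=\sum_iu_iE_i$ therefore satisfies $G^k=(\sum_iu_i^k)\cdot\mathrm{Id}$.
\end{proof}

\subsection{Comparison with general forms}

\begin{theorem}\label{Thm:Powers}
Let $R$ be admissible. There is a constant $C$, depending only on $R$ and $k_1,\ldots,k_r$, such that for all $a_1,\ldots,a_r\ge1$ and all $e\ge1$,
\[
0\le H^{\mathrm{pow}}_R(\dd;e)-H_R(\dd;e)\le C\,e^{\,n-1/3}.
\]
\end{theorem}

\begin{proof}
The first inequality is clear. For the second we begin with $R=P$.

Let $f_i\in P_{d_i}$ be arbitrary, and write $k=k_1$ and $a=a_1$. We claim that there is $g\in P_a$ with
\begin{equation}\label{Eq:Replace}
\dim\big(P/(g^k,f_2,\ldots,f_r)\big)_e\le\dim\big(P/(f_1,\ldots,f_r)\big)_e+O(e^{n-1/3}).
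\end{equation}

Let $N$ be free on $v_0,\ldots,v_{k-1}$, with $\deg v_l=la$, and put $v_k=0$. Let $M$ be free on $u_0,\ldots,u_{k-1},u'_2,\ldots,u'_r$, with $\deg u_l=(l+1)a$ and $\deg u'_i=d_i$. Define
\[
\alpha(u_l)=-v_{l+1},\qquad\beta(u_l)=v_l,\qquad\alpha(u'_i)=f_iv_0,\qquad\beta(u'_i)=0.
\]
Let $G$ be any $q\times q$ matrix with entries in $P_a$. In the cokernel of $\varphi_G$ we can eliminate $v_1,\ldots,v_{k-1}$, and we find
\[
\operatorname{coker}\varphi_G\cong P^q/(G^kP^q+f_2P^q+\ldots+f_rP^q).
\]

For $q=1$ this is the ring on the left of \eqref{Eq:Replace}. If $G^k=f_1\cdot\mathrm{Id}$, as in Lemma~\ref{Lem:Root}, it is a sum of $q$ copies of the ring on the right. In both cases the cokernel has dimension
\[
q\,(\dim N_e-\dim M_e)+z(\varphi_G;e)
\]
in degree $e$. So \eqref{Eq:Replace} follows from Theorem~\ref{Thm:Matrix} with $w=1$. Note that the constant in that theorem does not depend on $q$.

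Now start with a tuple attaining $H_P(\dd;e)$, and apply \eqref{Eq:Replace} to each of its entries in turn. This proves the theorem for $P$.

For general $R$ we choose the $g_i$ in $P$. By Lemma~\ref{Lem:Kernel}~ii) and \eqref{Eq:Hilb},
\[
H^{\mathrm{pow}}_R(\dd;e)\le\delta\,H^{\mathrm{pow}}_P(\dd;e)+O(e^{n-1}).
\]
The case of $P$ and Theorem~\ref{Thm:Universal} finish the proof.
\end{proof}

The module of syzygies is torsion free. This turns the estimate into an exact statement in slightly smaller degrees.

\begin{coro}\label{Cor:Powers}
Fix $R$, $k$ and $r>2^n$. Let $k_i=k$ and $d_i=d=ka$ for all $i$, and let $e^*$ be the first degree with $h(e^*)\le r\,h(e^*-d)$. There is a constant $C$ such that, for all large $a$ and all $e\le e^*-C\,d^{\,1-1/(3n)}$,
\[
H^{\mathrm{pow}}_R(\dd;e)=H_R(\dd;e)=h(e)-r\,h(e-d).
\]
\end{coro}

\begin{proof}
By Corollary~\ref{Cor:Series} we have $d\le e^*<2d$ and $Z_R(\dd;e^*-1)=0$. By Theorem~\ref{Thm:Powers}, the syzygies of general $k$-th powers in degree $e^*-1$ form a space of dimension $O(d^{n-1/3})$.

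A non-zero syzygy of degree $e^*-1-t$ has $p(t)$ independent multiples in degree $e^*-1$. Hence $t=O(d^{1-1/(3n)})$. In smaller degrees there are no syzygies, which gives the formula.
\end{proof}

\section{Examples}\label{Sec:Examples}

\subsection{Curves, surfaces and abelian varieties}

\begin{example}
Let $X$ be a curve of degree $\delta$ and arithmetic genus $g$, so that $h(t)=\delta t+1-g$ for large $t$. Fix $r\ge3$. For large $d$, Corollary~\ref{Cor:Series} shows that $r$ general forms of degree $d$ generate $R_{d+m}$ exactly when
\[
m\ge\frac{d}{r-1}+\frac{g-1}{\delta}.
\]
So the exact answer involves the genus, although the leading term does not.
\end{example}

\begin{example}
Let $X$ be a surface in characteristic zero. By Anick's theorem \cite{An} and Theorem~\ref{Thm:Universal}, for all degrees $\dd$ the number $H_R(\dd;e)/\delta$ differs by $O(e^{5/3})$ from the coefficient of $T^e$ in $[(1-T)^{-3}\prod_i(1-T^{d_i})]$. For five or more forms of the same large degree, Corollary~\ref{Cor:Series} gives the exact value.
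\end{example}

\begin{example}
Let $L$ be an ample and globally generated line bundle on an abelian variety of dimension $n$. Its section ring satisfies $h(t)=h(1)\,t^n$ for $t\ge1$. Fix $r>2^n$ and let $d$ be large. For a general $r$-dimensional subspace $W\subseteq H^0(L^d)$, the multiplication map
\[
W\otimes H^0(L^m)\longrightarrow H^0(L^{d+m})
\]
is injective for $m\le d/(r^{1/n}-1)$ and surjective for $m\ge d/(r^{1/n}-1)$.
\end{example}

\subsection{The role of the hypotheses}

\begin{example}\label{Ex:Reducible}
Theorem~\ref{Thm:MaxRank} fails for reducible algebraic sets. Let $X\subseteq\mathbb{P}^3$ be the disjoint union of a line and a smooth curve of genus one and degree $\delta'$. In large degrees, the coordinate ring of $X$ is the direct sum of the section rings of the two components.

Take three forms of degree $d=2m+1$ with $m$ large, and let $e=3m+1$. On the line, the multiplication map goes from dimension $3m+3$ to dimension $3m+2$, so it has a kernel. On the other component it goes from dimension $3m\delta'$ to dimension $(3m+1)\delta'$, so it has a cokernel.
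\end{example}

\begin{example}
The bound $d_0$ cannot be chosen uniformly for all admissible rings of given dimension and rank. Let $F\in P$ be square-free of degree $2d+2$, and let $R=P[y]/(y^2-F)$ with $\deg y=d+1$. Then $R_d=P_d$, and $y$ does not lie in the ideal generated by $R_d$. So $H_R(d,\ldots,d;d+1)\ge1$, however many forms are taken.
\end{example}

\end{document}
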